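\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\tp}{\mathsf T}
\title{A power gap for the growth of trace sets}
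\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for all large $R$, a nonarithmetic lattice in $\PSL_2(\R)$ has more than $R^{1+\delta}$ distinct traces of absolute value at most $R$, where $\delta>0$ depends only on an upper bound for the covolume. The same holds in $\PSL_2(\C)$ with $R^{2+\delta}$. This goes beyond the conjectures of Sarnak and Schmutz by a power of $R$.

For a Fuchsian lattice with a transcendental trace we show that the count is $R^{2-o(1)}$. This determines the growth exponent for all but countably many hyperbolic surfaces and proves a conjecture of Hao. We also construct surfaces showing that $\delta$ cannot be an absolute constant.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\F\in\{\R,\C\}$ and $\nu=\dim_\R\F$. Given a lattice $\Gamma<\PSL_2(\F)$, denote by $T(\Gamma)$ the set of traces of all lifts of its elements to $\SL_2(\F)$, and put
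$$
N_\Gamma(R)=\#\{t\in T(\Gamma)\mid |t|\le R\}.
$$
The lattice has \emph{bounded clustering} if the number of points of $T(\Gamma)$ in a unit ball of $\F$ is bounded independently of the ball.

\begin{theorem}\label{thm:main}
For every $V>0$ there is $\delta=\delta(V)>0$ such that, for lattices $\Gamma<\PSL_2(\F)$ of covolume at most $V$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is arithmetic;
\item $\Gamma$ has bounded clustering;
\item $N_\Gamma(R)\le R^{\nu+\delta}$ for an unbounded set of values of $R$.
\end{enumerate}
\end{theorem}

Luo and Sarnak \cite{LS} proved $(1)\Rightarrow(2)$ for Fuchsian groups. Sarnak \cite{Sarnak} conjectured the converse, and Schmutz \cite{Schmutz} conjectured that $N_\Gamma(R)=O(R)$ already forces arithmeticity. In the presence of cusps, Sarnak's conjecture was proved by Geninska and Leuzinger \cite{GL}, and its Kleinian analogue by Hao \cite{Hao23}. For Fuchsian lattices with cusps, Hao \cite{Hao25} deduced arithmeticity from $N_\Gamma(R)=o(R\log\log\log R)$ and asked for a Kleinian version.

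The closest work that covers cocompact lattices is Bogachev's proof of the positive trace gap conjecture \cite{Bogachev}. It shows that $T(\Gamma)$ is uniformly separated precisely when $\Gamma$ is derived from a quaternion algebra, and that otherwise $T(\Gamma)-T(\Gamma)$ is dense. The introduction of \cite{Bogachev} also reports that solutions of the conjectures of Sarnak and Schmutz were later proposed by an OpenAI model guided by Bogachev and Kolpakov. We have not seen that text. We claim no priority for these two conjectures, and our method may overlap with theirs. What Theorem~\ref{thm:main} adds to their statements is a gain of a power of $R$, at every large scale, over both fields, and with an exponent controlled by the covolume alone.

\begin{remark}
For a nonarithmetic lattice, \cite{Bogachev} gives pairs of arbitrarily close traces, with no rate. By Theorem~\ref{thm:main}, among the traces of size at most $R$ there are $\gg R^\delta$ in a single unit ball, and hence two at distance $O(R^{-\delta/\nu})$. Counting traces does not distinguish derived lattices from other arithmetic ones, so that part of \cite{Bogachev} is not recovered here.
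\end{remark}

The substance of Theorem~\ref{thm:main} is $(3)\Rightarrow(1)$. Suppose that the traces are algebraic. The pair $(\tr g,\tr gh)$ almost determines $g$, and $\tr gh+\tr gh^{-1}=\tr h\tr g$. If there are few traces, this gives so many linear relations that a large part of the trace set lies in an approximate additive group $A$. We show that, for prescribed loxodromic elements $h$, the trace of a very high power of $h$ multiplies the small elements of $A$ back into $A$. Comparing two such multipliers by the product formula, we find that translation lengths at all places of the trace field are nearly proportional. Theorems of Benoist and Breuillard then rule this out for nonarithmetic lattices of bounded covolume.

\medskip

Transcendental traces occur only for $\F=\R$. For them a different argument, which reads a word off the zeros of its trace function, gives the largest possible exponent.

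\begin{theorem}\label{thm:trans}
If a lattice $\Gamma<\PSL_2(\R)$ has a transcendental trace, then $N_\Gamma(R)=R^{2-o(1)}$ as $R\to\infty$.
\end{theorem}

Hao \cite{Hao25} showed that trace growth faster than $R^{2-\varepsilon}$ occurs on a set of positive Weil--Petersson volume in the moduli space $\mathcal M_g$, $g\ge3$, whose relative volume tends to one with $g$. It is conjectured in \cite[\S1.2]{Hao25} that this set has full measure for some $\varepsilon<1$ and all large $g$. By Theorem~\ref{thm:trans}, its complement is countable for every $\varepsilon>0$ and every $g\ge2$.

One might hope for an absolute $\delta$ in Theorem~\ref{thm:main}. This is false.

\begin{theorem}\label{thm:example}
For every $\varepsilon>0$ there is a nonarithmetic cocompact lattice $\Gamma<\PSL_2(\R)$ with $T(\Gamma)\subset\Q$ and $N_\Gamma(R)=O(R^{1+\varepsilon})$.
\end{theorem}

Earlier nonarithmetic examples with exponent below two are the semi-arithmetic groups treated by Belolipetsky, Cosac, D\'oria, and Teixeira Paula \cite{BCDPm}. Ours have nonintegral traces, so they are not semi-arithmetic.

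For a closed hyperbolic surface $S$, let $\mathcal L(S)$ be the set of lengths of its closed geodesics, primitive or not.

\begin{corollary}\label{cor:moduli}
For every $g\ge2$ there is $\beta_g>1/2$ with the following properties.
\begin{enumerate}
\item If $S\in\mathcal M_g$ is nonarithmetic, then $\#(\mathcal L(S)\cap[0,L])\ge e^{\beta_gL}$ for all large $L$.
\item For all but countably many $S\in\mathcal M_g$, this number is $e^{(1-o(1))L}$.
\end{enumerate}
If $|l-l'|\ge ce^{-\beta\max\{l,l'\}}$ for some $c,\beta>0$ and all distinct $l,l'\in\mathcal L(S)$, then $\beta\ge\beta_g$ in the first case and $\beta\ge1$ in the second.
\end{corollary}

The value $\beta=1/2$ was excluded in \cite{Bogachev}. Our proof gives no explicit $\delta(V)$, and we do not determine the exact exponent of a nonarithmetic lattice with algebraic traces.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, using Theorem~\ref{thm:trans}, whose independent proof is in Section~\ref{sec:trans}. Corollary~\ref{cor:moduli} is deduced in Section~\ref{sec:lengths}, and Theorem~\ref{thm:example} is proved in Section~\ref{sec:example}.

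\section{Preliminaries}\label{sec:prelim}

From now on we work with lattices in $\SL_2(\F)$. The invariant trace field $k=\Q(\tr^2\gamma\mid\gamma\in\Gamma)$ depends only on the commensurability class. It contains the traces of the finite-index subgroup $\Gamma^{(2)}$ generated by squares, and it is a number field if $\F=\C$; see \cite[Chapter 3]{MR}. Call $\Gamma$ \emph{reduced} if it is torsion-free and its traces lie in $k$. Every lattice has a reduced subgroup of finite index, and a lower bound for the number of traces of the subgroup applies to the lattice. In this section $\Gamma$ is reduced, and implied constants may depend on $\Gamma$.

In a torsion-free discrete subgroup of $\SL_2(\C)$, an element sending a fixed point of a loxodromic element $h$ to a fixed point of $h$ commutes with $h$. The centralizer of $h$ is cyclic and malnormal.

\subsection{Lattice points}

Let $\|g\|$ be the operator norm and $\Gamma_R=\{\gamma\in\Gamma\mid\|\gamma\|\le R\}$. For the standard base point $o\in\HH^{\nu+1}$ we have $d(o,go)=2\log\|g\|$, and $|\Gamma_R|\asymp R^{2\nu}$ by \cite{LP}. Write $\ell(g)$ for the logarithm of the spectral radius of $g$. All closed geodesics meet a fixed compact set, so each loxodromic $\gamma$ has a conjugate in $\Gamma$ of norm $O(|\tr\gamma|)$. Hence
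\begin{equation}\label{eq:upper}
N_\Gamma(R)\ll R^{2\nu}.
\end{equation}
This bound also holds for lattices with torsion, for the same reason.

\begin{lemma}\label{lem:shadow}
Let $a\in\F^2$ be a unit vector. The number of $\gamma\in\Gamma_R$ with $|\gamma a|\le\varepsilon R$ is $O(\varepsilon^\nu R^{2\nu})$, uniformly in $a$ and $\varepsilon$. The same holds with $\gamma^\tp a$ in place of $\gamma a$.
\end{lemma}

\begin{proof}
By discreteness it suffices to bound the Haar measure of the set where $\|g\|\le2R$ and $|ga|\le2\varepsilon R$. We may assume that $x=ga$ is the first column. The second column is $y(x)+sx$ with $s\in\F$, and Haar measure is $dx\,ds$. The measure is therefore $\ll\int_{|x|\le2\varepsilon R}(R/|x|)^\nu dx\ll\varepsilon^\nu R^{2\nu}$. For the last assertion use the lattice $\Gamma^\tp$.
\end{proof}

The next proof is Kaufman's argument for the projection theorem \cite{Kaufman}.

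\begin{lemma}\label{lem:spread}
Let $K\ge1$, $1\le\sigma\le Q$, and $M\in\SL_2(\F)$ with $\|M\|^2\ge\sigma$. If $P\subset\Gamma_Q\times\Gamma_Q$ and $|P|\ge Q^{4\nu}/K$, then $\{\tr(g_1g_2M)\mid(g_1,g_2)\in P\}$ has a $(Q^2\|M\|/\sigma)$-separated subset with $\gg\sigma^\nu/(K^4\log2\sigma)$ elements.
\end{lemma}

\begin{proof}
Write $x\cdot y=x^\tp y$. The singular value decomposition has the form $M=\|M\|ab^\tp+\|M\|^{-1}a'b'^\tp$ with unit vectors $a,b,a',b'$. Put $x=g_1^\tp b/Q$ and $y=g_2a/Q$. Then $\tr(g_1g_2M)/(Q^2\|M\|)$ is within $1/\sigma$ of $x\cdot y$.

Let $\beta^\nu=c/K$ with $c>0$ small. Discard all $g_1$ with $|x|<\beta$ and all $g_2$ with $|y|<\beta$. By Lemma~\ref{lem:shadow}, at least half of $P$ remains. For a unit vector $e$ and $g\in\SL_2(\F)$, the singular value decomposition of $g$ gives
$$
|ga|\,|g^\tp e|\le\|g\|\,|e\cdot ga|+4.
$$
So if $\varepsilon\ge1/\sigma$ and $|e\cdot y|\le\varepsilon$, then $|g_2^\tp e|\le5\varepsilon Q/\beta$. There are $O(K\varepsilon^\nu Q^{2\nu})$ such $g_2$. The same bound holds for the $g_1$ with $|e\cdot x|\le\varepsilon$, and hence for those with $x$ in a given ball of radius $\varepsilon$. Splitting dyadically according to $|x-x'|$, we obtain
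$$
\#\{(g_1,g_1',g_2)\mid|(x-x')\cdot y|\le4/\sigma\}\ll K^2\sigma^{-\nu}Q^{6\nu}\log2\sigma.
$$
If a maximal separated set of traces has $n$ elements, the numbers $x\cdot y$ arising from $P$ lie in $n$ balls of radius $2/\sigma$. By Cauchy--Schwarz, the left side is then $\gg|P|^2/(nQ^{2\nu})$. The lemma follows.
\end{proof}

\subsection{Heights and translation lengths}

\begin{lemma}\label{lem:poly}
Let $\rho$ be a homomorphism from $\Gamma$ to $\SL_2$ of a local field of characteristic zero, with $\tr\rho(p)=\pm2$ for all parabolic $p$. Then $\log\|\rho(\gamma)\|\ll_\rho1+\log\|\gamma\|$.
\end{lemma}

\begin{proof}
An element $p$ of a fixed cusp group has word length $O(\|p\|)$ in that group. Up to sign, the image of the cusp group consists of commuting unipotent matrices. Hence $\|\rho(p)\|\ll\|p\|$.

Remove an invariant family of horoballs which avoid $o$, are at mutual distance at least one, and have cocompact complement. On the segment $[o,\gamma o]$, mark the points where it enters or leaves a horoball, and subdivide the parts outside the horoballs into unit steps. Replacing the marks by nearby orbit points gives $\gamma=\gamma_1\cdots\gamma_m$, where each $\gamma_j$ lies in a fixed finite set or in one of finitely many fixed cusp groups, and $\sum_j(1+\log\|\gamma_j\|)\ll1+\log\|\gamma\|$. Now multiply the bounds for the factors.
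\end{proof}

Suppose for the rest of this subsection that $k$ is a number field. Then $\Gamma$ is conjugate in $\SL_2(\C)$ to a group of matrices over a finite extension of $k$. Normalize the absolute values $|\cdot|_v$ of $k$ in the usual way, with the square of the modulus at complex places, so that $\prod_v|x|_v=1$ for $x\ne0$. Extend each of them to $\overline k$. Fix a finite set $S$ of places, containing the archimedean ones, outside which all traces are integral.

If $\gamma$ has eigenvalues $\lambda^{\pm1}$, put $\ell_v(\gamma)=\bigl|\log|\lambda|_v\bigr|$. This equals $\log^+|\tr\gamma|_v$ at finite places and differs from it by an absolutely bounded amount at the others. All $\ell_v(\gamma)$ vanish unless $\gamma$ is loxodromic. For loxodromic elements define
$$
u_v(\gamma)=\frac{\ell_v(\gamma)}{\ell(\gamma)},\qquad
s(\Gamma)=\sup_\gamma\sum_vu_v(\gamma),\qquad
\omega(\Gamma)=\sup_{\gamma,\gamma'}\sum_v|u_v(\gamma)-u_v(\gamma')|.
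$$
Lemma~\ref{lem:poly}, applied to powers of $\gamma$, shows that $1\le s(\Gamma)<\infty$. Since $u_v(\gamma^n)=u_v(\gamma)$, both $s$ and $\omega$ make sense for all lattices with algebraic traces and are commensurability invariants. The number $s$ is an adelic relative of the stretch introduced in \cite{BCDP}.

\begin{lemma}\label{lem:fibre}
For a fixed loxodromic $h\in\Gamma$, every fibre of the map $\gamma\mapsto(\tr\gamma,\tr\gamma h)$ on $\Gamma_R$ has at most $R^{o(1)}$ elements.
\end{lemma}

\begin{proof}
Conjugate so that $h$ is diagonal and all matrix entries lie in a ring of $S'$-integers of a number field, with $S'$ finite. By Lemma~\ref{lem:poly}, the entries of $\gamma\in\Gamma_R$ have logarithmic height $O(\log R)$. The two traces determine $\gamma_{11}$ and $\gamma_{22}$, and hence $\gamma_{12}\gamma_{21}$. If this product is zero, then $\gamma$ is diagonal and is determined. Otherwise the divisor bound leaves $R^{o(1)}$ possibilities for the ideal $(\gamma_{12})$. By the unit theorem, each has $(\log R)^{O(1)}$ generators of logarithmic height $O(\log R)$.
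\end{proof}

\subsection{Approximate groups}\label{subsec:add}

Here all objects depend on an index $i\to\infty$, including a parameter $X\to\infty$. Write $a\lesssim b$ for $a\le X^{o(1)}b$, and $a\approx b$ if also $b\lesssim a$. For finite nonempty subsets of an abelian group, write $E\prec F$ if $E$ is covered by $X^{o(1)}$ translates of $F$. This relation is transitive and is compatible with sums and homomorphisms. An \emph{approximate group} is a set $A=-A$ containing $0$ with $A+A\prec A$. We use four facts.

\begin{enumerate}
\item[(A1)] If $|E+F|\lesssim|F|$ or $|E-F|\lesssim|F|$, then $E\prec F-F$. If in addition $|E|\approx|F|$, then $E-E$ is an approximate group of size $\approx|E|$.
\item[(A2)] If $A$ is an approximate group, $E\prec A$, and $|E|\gtrsim|A|$, then $A\prec E-E$.
\item[(A3)] Let $G\subset E\times F$ with $|G|\gtrsim n^2$. Suppose that $E$, $F$, and $\{x-y\mid(x,y)\in G\}$ have size $\lesssim n$. Then there are $E'\subset E$ and $F'\subset F$ with $|E'-F'|\lesssim n$ and $|G\cap(E'\times F')|\gtrsim n^2$.
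\item[(A4)] Let $\chi$ be a homomorphism to $\F$. If $\diam\chi(E)\lesssim\varrho$, and distinct points of $F$ have images at distance at least $\varrho$, then $|E+F|\gtrsim|E||F|$.
\end{enumerate}

Fact (A1) is Ruzsa's covering lemma together with the Pl\"unnecke--Ruzsa inequalities \cite[Lemma 2.14 and \S6.5]{TV}, and it implies (A2). For (A4), pass to a subset of $E$ of size $\gtrsim|E|$ whose image has diameter less than $\varrho$; all sums are then distinct.

Fact (A3) is a known form of the Balog--Szemer\'edi--Gowers theorem. To derive it, delete the vertices of $E$ of less than half the average degree. The usual form \cite[Theorem 2.29]{TV} and (A1) give $E'$ of size $\approx n$ such that $E'-E'$ is an approximate group of size $\approx n$. This set meets $\gtrsim n^2$ edges. Let $F'$ consist of the $y$ with at least half the average number of neighbours in $E'$, so that half of these edges survive. For $y\in F'$, the set $E'-y$ contains $\gtrsim n$ of the differences along $G$. A maximal disjoint family of these sets thus has $\lesssim1$ members. Hence $F'\prec E'-E'$, and $|E'-F'|\lesssim n$.

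\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The algebraic case consists of two statements.

\begin{proposition}\label{prop:gap}
For every $\kappa>0$ there is $\delta>0$ such that each lattice with algebraic traces and $\omega(\Gamma)\ge\kappa s(\Gamma)$ satisfies $N_\Gamma(R)>R^{\nu+\delta}$ for all large $R$.
\end{proposition}

\begin{proposition}\label{prop:osc}
For every $V>0$ there is $\kappa>0$ such that each nonarithmetic lattice with algebraic traces and covolume at most $V$ satisfies $\omega(\Gamma)\ge\kappa s(\Gamma)$.
\end{proposition}

\subsection{Additive structure of a small trace set}

Suppose that Proposition~\ref{prop:gap} fails for some $\kappa$. Then for every $i$ there is a reduced lattice $\Gamma$ with $\omega\ge\kappa s$ and with $N_\Gamma(Y)\le Y^{\nu+1/i}$ for an unbounded set of $Y$. We omit the index $i$. Choose loxodromic $f_0,f_1\in\Gamma$ with
\begin{equation}\label{eq:osc}
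\sum_v\max\{0,u_v(f_1)-u_v(f_0)\}\ge\kappa s/3.
\end{equation}
They have no common power, so after replacing them by powers we may assume that they generate a Schottky group. Put $h_0=f_0^2$ and $h_1=f_1^2$.

The symbols $O$ and $\ll$ will denote constants depending on $(\Gamma,f_0,f_1)$. The parameter $X$ is chosen last. We take it so that
\begin{equation}\label{eq:few}
N_\Gamma(X\log X)\lesssim X^\nu,
\end{equation}
and so large that the finitely many constants used below are at most $\log X$. We also require that the factors $(\log X)^{O(1)}$ and the bounds from Lemma~\ref{lem:fibre} be $X^{o(1)}$ as $i\to\infty$. We may then use the notation of Section~\ref{subsec:add}. The number of steps in the argument will not depend on $i$.

The set $\mathcal E=\{I,h_0,h_1,h_0h_1\}$ is a basis of $M_2(\F)$. Let $\Delta\ne0$ be its Gram determinant for the trace form. Let $\mathcal K$ consist of the values at $(\tr h_0,\tr h_1,\tr h_0h_1,\Delta^{-1})$ of integer polynomials independent of $i$, and let $\mathcal B$ be the $\mathcal K$-span of $\mathcal E$. By the Cayley--Hamilton identities \cite[\S3.5]{MR}, $\mathcal B$ is a ring and $\Delta$ is a universal integer polynomial in the three traces. By Cramer's rule, $\mathcal B$ contains the basis $(e^*)$ dual to $\mathcal E$.

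\begin{lemma}\label{lem:structure}
Let $\Sigma\subset\Gamma$ consist of $\gtrsim X^{2\nu}$ elements of norm $O(X)$. Then $|\tr\Sigma|\approx X^\nu$. Moreover, there are $\Sigma'\subset\Sigma$ with $|\Sigma'|\gtrsim X^{2\nu}$ and an approximate group $A\subset k$ with $|A|\approx X^\nu$ such that
$$
\theta A\prec A\quad(\theta\in\mathcal K),\qquad\tr(\Sigma'b)\prec A\quad(b\in\mathcal B).
$$
\end{lemma}

\begin{proof}
Let $f$ be one of $f_0,f_1,h_0,h_1,h_0h_1,h_0h_1^{-1}$, and put $t=\tr f\ne0$. By Lemma~\ref{lem:fibre}, the pair $(x,y)=(\tr\gamma,\tr\gamma f)$ takes $\gtrsim X^{2\nu}$ values on $\Sigma$. By \eqref{eq:few}, each of
$$
x,\qquad y,\qquad tx-y=\tr\gamma f^{-1},\qquad ty-x=\tr\gamma f^2
$$
takes $\lesssim X^\nu$ values. So $x$ and $y$ take $\approx X^\nu$ values, which proves the first assertion.

Apply (A3) to the pairs $(tx,y)$ and then to the pairs $(ty,x)$, for each $f$ in turn, shrinking $\Sigma$ each time. We obtain $\Sigma'$ of size $\gtrsim X^{2\nu}$ such that $E=\tr\Sigma'$ and $E_f=\tr(\Sigma'f)$ satisfy
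$$
|E|\approx|E_f|\approx|tE-E_f|\approx|tE_f-E|\approx X^\nu.
$$
By (A1), $A=E-E$ is an approximate group of size $\approx X^\nu$, and
$$
E_f\prec tA,\qquad tE_f\prec A,\qquad tE\prec E_f-E_f.
$$
The last two relations give $t^2A\prec A$.

The property $\theta A\prec A$ is preserved by sums, differences, and products. By (A2), it is also preserved by inverses of nonzero elements. It holds for $\tr h_m=\tr^2f_m-2$, where $m=0,1$. Hence it holds for the nonzero number $\tr h_0h_1+\tr h_0h_1^{-1}=\tr h_0\tr h_1$. Dividing $\tr^2h_0h_1-\tr^2h_0h_1^{-1}$ by this number, we see that it holds for $\tr h_0h_1$, and so for all of $\mathcal K$. Therefore $\tr(\Sigma'e)\prec A$ for $e\in\mathcal E$, and linearity finishes the proof.
\end{proof}

We need the same structure at a smaller scale, where \eqref{eq:few} gives no direct information. Put
$$
r=X^{1/13},\qquad\tau=r^2,\qquad Q=\tau^2,\qquad R=Q^3=X/r.
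$$

\begin{lemma}\label{lem:descent}
There are $\Sigma\subset\Gamma_R$ with $|\Sigma|\gtrsim R^{2\nu}$ and an approximate group $A\subset k$ with $|A|\lesssim R^\nu$ such that:
\begin{enumerate}
\item $\theta A\prec A$ for $\theta\in\mathcal K$, and $\tr(\Sigma b)\prec A$ for $b\in\mathcal B$;
\item for $\sigma\in\{\tau,\tau^2\}$, the set $\tr\Sigma$ has an $(R/\sigma)$-separated subset of size $\gtrsim\sigma^\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(g_1,g_2,g_3,h)\in\Gamma_Q^3\times\Gamma_r$, write $g=g_1g_2g_3$, and consider the five products $hg$ and $geh$, $e\in\mathcal E$. Applying Lemma~\ref{lem:shadow} to one factor at a time shows that all five have norm $\gg X$ for at least half of the tuples. Keep only these tuples.

Each product map then has fibres of size $O(1)$. Indeed, if the product is $\gamma$, any initial subproduct sends $o$ into two fixed balls, centred at $o$ and $\gamma o$, whose radii add up to $d(o,\gamma o)+O(1)$. In hyperbolic space such an intersection has diameter $O(1)$.

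Apply Lemma~\ref{lem:structure} to the five products in turn. This leaves a set $\Omega$ of $\gtrsim X^{2\nu}$ tuples and approximate groups $A_0,A_e$ of size $\approx X^\nu$ with
$$
\{\tr(hgb)\}\prec A_0,\qquad\{\tr(gehb)\}\prec A_e\qquad(b\in\mathcal B).
$$
Here braces denote the set of values on $\Omega$. The set $\{\tr(geh)\}=\{\tr(hge)\}$ has size $\approx X^\nu$ and is $\prec$ both $A_e$ and $A_0$. Thus $A_e\prec A_0$ by (A2). By linearity, $\{\tr(gbhb')\}\prec A_0$ for all $b,b'\in\mathcal B$. The identity $\sum_eeMe^*=(\tr M)I$ now gives
\begin{equation}\label{eq:product}
\{\tr(gb)\tr(hc)\}=\Bigl\{\sum_{e\in\mathcal E}\tr(g\,be\,h\,ce^*)\Bigr\}\prec A_0\qquad(b,c\in\mathcal B).
\end{equation}

Let $\Omega_h\subset\Gamma_Q^3$ be the fibre of $\Omega$ over $h$. For some $\mu\gtrsim1$, there are $\gtrsim r^{2\nu}$ elements $h$ for which $\Omega_h$ has density at least $\mu$. By Lemma~\ref{lem:fibre}, for $c=I$ or $c=h_0$ they give $\gtrsim r^\nu$ values of $\tr(hc)$, all of size $O(r)$. Some ball of radius $\lesssim1$ therefore contains $\lceil2/\mu\rceil$ distinct values. Choose one $h$ for each. By Cauchy--Schwarz, two of the corresponding fibres intersect in a set of density at least $\mu^2/2$. We have found $h,h'$ with
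$$
z=\tr(hc)-\tr(h'c)\ne0,\qquad|z|\lesssim1,\qquad|\Omega_h\cap\Omega_{h'}|\gtrsim R^{2\nu}.
$$

Let $\Sigma$ be the set of products $g$ of triples in $\Omega_h\cap\Omega_{h'}$. Then $|\Sigma|\gtrsim R^{2\nu}$. Fix the most frequent $g_3$ among these triples. Since $\|g_3\|\gg Q$, Lemma~\ref{lem:spread} with $M=g_3$ gives (2), after thinning the separated sets by a factor $O(1)$.

Put $A^\circ=\{x\in A_0-A_0\mid|x|\le R\}$. Any set $E\prec A_0$ of diameter $\lesssim R$ splits into $\lesssim1$ pieces of diameter at most $R$, each inside a translate of $A_0$. Thus $E\prec A^\circ$. It follows that $A^\circ$ is an approximate group, that $\theta A^\circ\prec A^\circ$ for $\theta\in\mathcal K$, and, by \eqref{eq:product}, that $z\tr(\Sigma b)\prec A^\circ$.

Finally, fix the most frequent pair $(g_3,h'')$ in the last two coordinates of $\Omega$, and apply Lemma~\ref{lem:spread} with $M=g_3h''$ and $\sigma=r$. It gives $\gtrsim r^\nu$ points of $\{\tr(gh)\}\prec A_0$ at mutual distance $\gg R$. By (A4), $r^\nu|A^\circ|\lesssim|A_0|$, so $|A^\circ|\lesssim R^\nu$. Take $A=z^{-1}A^\circ$.
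\end{proof}

\subsection{Large multipliers and the product formula}

Keep $\Sigma$ and $A$ from Lemma~\ref{lem:descent}. For $m=0,1$, put $j_m=\lfloor\log r/\ell(h_m)\rfloor$ and $t_m=\tr h_m^{2j_m}$. Then
\begin{equation}\label{eq:sizes}
|t_m|\asymp\tau,\qquad\max\{1,|t_m|_v\}\asymp\tau^{u_v(f_m)}\quad(v\in S).
\end{equation}

\begin{lemma}\label{lem:mult}
Let $D\subset k$ satisfy $D\prec A$ and $\diam D\lesssim R/\tau$. Then $t_0D\prec A$ and $t_1D\prec A$.
\end{lemma}

\begin{proof}
Write $h=h_m$ and $j=j_m$, and let $\lambda\in\F$ be the eigenvalue of $h$ with $|\lambda|>1$. Put $p_n=(\lambda^n-\lambda^{-n})/(\lambda-\lambda^{-1})\in k$. Then $|p_j|\asymp|\lambda|^j\asymp r$, and
\begin{equation}\label{eq:power}
h^{\pm j}=p_jh^{\pm1}-p_{j-1}I.
\end{equation}
The pair $(x,y)=(\tr g,\tr gh)$ takes $\gtrsim R^{2\nu}$ values on $\Sigma$. By \eqref{eq:few}, the number $p_jy-p_{j-1}x=\tr gh^j$ takes $\lesssim(Rr)^\nu$ values. So some level set contains $\gtrsim(R/r)^\nu$ pairs. Fix one of them, $(x_0,y_0)$, and write all of them as $(x_0,y_0)+z(p_j,p_{j-1})$ with $z\in Z\subset k$. Then
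$$
|Z|\gtrsim(R/r)^\nu,\qquad p_jZ\prec A,\qquad p_{j-1}Z\prec A,\qquad|z|\ll R/r\quad(z\in Z).
$$

In the two-dimensional algebra $k[h]$, put $\mathbf A=A+Ah$ and $\mathbf Z=Z+Zh$. Then $\mathbf A$ is an approximate group of size $\lesssim R^{2\nu}$, and $|\mathbf Z|\gtrsim R^{2\nu}/\tau^\nu$. Since $(\tr h)A\prec A$, we have $h^{\pm1}\mathbf A\prec\mathbf A$ and $\tr\mathbf A\prec A$. Thus \eqref{eq:power} gives $h^{\pm j}\mathbf Z\prec\mathbf A$.

Let $\chi:k[h]\to\F$ be the $k$-algebra homomorphism with $\chi(h)=\lambda$. The set $E=D+h^{-j}\mathbf Z$ satisfies $E\prec\mathbf A$ and $\diam\chi(E)\lesssim R/\tau$. Add to it the separated set from Lemma~\ref{lem:descent}(2) with $\sigma=\tau$. By (A4), we get $\tau^\nu|E|\lesssim|\mathbf A|$, so $|E|\lesssim|\mathbf Z|$. Now (A1) gives $D\prec h^{-j}(\mathbf Z-\mathbf Z)$. Hence
$$
h^{2j}D\prec h^j(\mathbf Z-\mathbf Z)\prec\mathbf A,
$$
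and taking traces proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
For a finite set $D$ of $S$-integers of $k$, let $\diam_vD=\max_{x,y\in D}|x-y|_v$ and
$$
\Pi(D)=\prod_{v\in S}\diam_vD.
$$
By the product formula, $\Pi(D)\ge1$ whenever $|D|\ge2$.

Lemmas~\ref{lem:fibre} and~\ref{lem:descent}(1) give $|\tr\Sigma|\gtrsim R^\nu$. By the definition of $s$, every $x\in\tr\Sigma$ satisfies $\prod_v\max\{1,|x|_v\}\ll R^s$. Sort these $x$ by the integer parts of $\log^+|x|_v$, $v\in S$, and also by their position in a cover by $O(\tau^\nu)$ balls of radius $R/\tau$. The largest class $D_0$ satisfies
$$
|D_0|\gtrsim(R/\tau)^\nu,\qquad\diam D_0\le2R/\tau,\qquad\Pi(D_0)\lesssim R^s=\tau^{6s}.
$$
We claim that every $D\subset D_0$ with $|D|\gtrsim(R/\tau)^\nu$ has a subset $D'$ with
\begin{equation}\label{eq:shrink}
|D'|\gtrsim|D|,\qquad\Pi(D')\lesssim\tau^{-\kappa s/3}\,\Pi(D).
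\end{equation}

By (A4) and Lemma~\ref{lem:descent}(2) with $\sigma=\tau^2$, a ball of radius $R/\tau^2$ contains $\lesssim(R/\tau^2)^\nu$ points of $D$. So $D$ has an $(R/\tau^2)$-separated subset of size $\gtrsim\tau^\nu$. After multiplication by $t_0$, its points are at mutual distance $\gg R/\tau$. By (A4) again,
$$
E=D+t_0D\quad\text{satisfies}\quad|E|\gtrsim R^\nu\gtrsim|A|.
$$
Lemma~\ref{lem:mult} gives $E\prec A$ and $t_1D\prec A$. Hence $t_1D\prec E-E$ by (A2). Choose $D'\subset D$ with $|D'|\gtrsim|D|$ and with $t_1D'$ inside one translate of $E-E$. For each $v\in S$,
$$
\diam_vD'\le\min\Bigl\{1,\ \frac{16\max\{1,|t_0|_v\}}{|t_1|_v}\Bigr\}\diam_vD.
$$
Taking the product over $v$ and using \eqref{eq:sizes} and \eqref{eq:osc} proves \eqref{eq:shrink}.

Apply \eqref{eq:shrink} exactly $\lceil21/\kappa\rceil$ times, starting from $D_0$. The resulting set has $\gtrsim(R/\tau)^\nu$ elements and satisfies $\Pi\lesssim\tau^{-s}\le\tau^{-1}$. For large $i$ this contradicts the product formula.
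\end{proof}

\subsection{Lattices of bounded covolume}

We use two published results. Benoist \cite{Benoist} proved that the Jordan projections of a Zariski dense subgroup of a connected semisimple real algebraic group span a closed cone with nonempty interior. In particular, for a Zariski dense subgroup of the real group $\SL_2(\F)\times\SL_2(\F')$, where $\F'\in\{\R,\C\}$, the pairs $(\ell(g),\ell(g'))$ do not lie on a line. Breuillard's height gap theorem \cite[\S1]{Breuillard} provides $N$ and $\varepsilon_0>0$ with the following property. If a finite set $F\subset\GL_2(\overline\Q)$ contains $I$ and generates a group that is not virtually solvable, then some element of $F^N$ has an eigenvalue of absolute logarithmic height greater than $\varepsilon_0$.

\begin{lemma}\label{lem:rigid}
Let $\Lambda<\SL_2(\F)$ be a lattice, and let $\phi_i:\Lambda\to\SL_2(\F)$ be homomorphisms with traces in number fields $k_i$. Let $v_i$ be a place of $k_i$ and let $c_i>0$. Suppose that the $c_i$ with $v_i$ archimedean are bounded away from zero, and that
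$$
\ell_{v_i}(\phi_i\gamma)/c_i\longrightarrow\ell(\gamma)\qquad(\gamma\in\Lambda).
$$
Then, for large $i$, the place $v_i$ is archimedean and $c_i\le3$. Moreover, there are embeddings $\sigma_i:k_i\to\C$ inducing $v_i$ such that $\sigma_i(\tr^2\phi_i\gamma)\to\tr^2\gamma$ for all $\gamma\in\Lambda$.
\end{lemma}

\begin{proof}
Suppose that, along a subsequence, $v_i$ is finite or $c_i\to\infty$. Let $a,b\in\Lambda$ be loxodromic. Apply $c_i^{-1}\log^+|\cdot|_{v_i}$ to the three terms of the identity $\tr ab+\tr ab^{-1}=\tr a\tr b$ for their images under $\phi_i$. In the limit, the triangle inequality shows that the maximum of
$$
\ell(ab),\qquad\ell(ab^{-1}),\qquad\ell(a)+\ell(b)
$$
is attained at least twice. Now diagonalize a loxodromic $h\in\Lambda$, with eigenvalues $\lambda^{\pm1}$. By Borel density there is $g\in\Lambda$ such that $0,1,|\xi|,|1+\xi|$ are distinct, where $\xi=g_{12}g_{21}$. For $a=gh^ng^{-1}$ and $b=h^n$,
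$$
\tr ab=2+(1+\xi)(\lambda^n-\lambda^{-n})^2,\qquad\tr ab^{-1}=2-\xi(\lambda^n-\lambda^{-n})^2.
$$
After subtracting $2n\ell(h)$, the three numbers above tend to the distinct limits $\log|1+\xi|$, $\log|\xi|$, $0$. This is a contradiction.

Thus $v_i$ is eventually induced by an embedding $\sigma_i$, and $c_i$ is bounded. The characters $\sigma_i\circ\tr\circ\phi_i$ are then pointwise bounded. The set of characters is closed \cite[\S1.4]{CS}, so along a further subsequence of any subsequence they converge to the character of some $\rho:\Lambda\to\SL_2(\C)$. We may also assume that $c_i/[(k_i)_{v_i}:\R]\to c>0$, so that $\ell\circ\rho=c\ell$.

The commutator subgroup of any finite-index subgroup of $\Lambda$ contains loxodromic elements. Hence $\rho(\Lambda)$ is not virtually solvable, and it is unbounded. The Lie algebra of its real Zariski closure is therefore conjugate to $\mathfrak{sl}_2(\F')$ with $\F'=\R$ or $\C$. By Benoist's theorem, the Zariski closure of the graph of $\rho$ has a Lie algebra properly contained in $\mathfrak{sl}_2(\F)\oplus\mathfrak{sl}_2(\F')$. It surjects onto both simple factors, so it is the graph of an isomorphism intertwining $\Ad\gamma$ and $\Ad\rho(\gamma)$. Such an isomorphism is $\F$-linear or conjugate-linear. Since $\tr\Ad=\tr^2-1$, the function $\tr^2\circ\rho$ equals $\tr^2$ or its complex conjugate. In particular $c=1$. Replacing $\sigma_i$ by $\overline\sigma_i$ where necessary proves the lemma.
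\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:osc}]
Suppose that $\Gamma_i$ are nonarithmetic lattices with algebraic traces and covolume at most $V$, and that $\omega_i/s_i\to0$. Let $n_i$ be the degree of the invariant trace field $k_i$.

We begin as in the proof of Wang's finiteness theorem \cite{Wang}. By the Kazhdan--Margulis theorem, after conjugation all $\Gamma_i$ meet a fixed neighbourhood of $I$ trivially. By Chabauty's theorem, a subsequence converges to a lattice $\Gamma_\infty$; see \cite[Chapters I and XI]{Rag}. This lattice is finitely presented, so approximating its generators gives homomorphisms $\phi_i:\Gamma_\infty\to\Gamma_i$ converging to the inclusion. Restrict them to a torsion-free subgroup $\Lambda$ of finite index in $\Gamma_\infty^{(2)}$. Their traces then lie in $k_i$.

For large $i$, the group $\phi_i(\Lambda)$ contains a Schottky group. Breuillard's theorem gives an element $\gamma$ of a fixed finite subset of $\Lambda$ with $\sum_v\ell_v(\phi_i\gamma)\ge\varepsilon_0n_i$. The sum is at most $s_i\ell(\phi_i\gamma)$, so
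\begin{equation}\label{eq:heightgap}
s_i\ge\eta n_i
\end{equation}
for some $\eta>0$ independent of $i$.

Choose a loxodromic $\gamma_i\in\Gamma_i$ such that the weights $c_v=u_v(\gamma_i)$ have sum at least $3s_i/4$. For each fixed $\gamma\in\Lambda$,
$$
\sum_v|\ell_v(\phi_i\gamma)-c_v\ell(\gamma)|\le\omega_i\ell(\phi_i\gamma)+s_i|\ell(\phi_i\gamma)-\ell(\gamma)|=o(s_i).
$$
Discard the places of weight zero and the archimedean places with $c_v<\eta/8$. By \eqref{eq:heightgap}, their total weight is at most $s_i/8$. Markov's inequality and a diagonal argument give sets $P_i$ of remaining places such that
$$
\sum_{v\in P_i}c_v\ge s_i/2,\qquad\max_{v\in P_i}|\ell_v(\phi_i\gamma)/c_v-\ell(\gamma)|\to0\quad(\gamma\in\Lambda).
$$
Lemma~\ref{lem:rigid} applies to every selection $v_i\in P_i$, so its conclusions hold uniformly on $P_i$. For large $i$, all places in $P_i$ are archimedean, and
$$
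n_i\ge|P_i|\ge s_i/6\ge\beta n_i,\qquad\text{where }\beta=\eta/6.
$$

Fix $\gamma\in\Lambda$ and put $x_i=\tr^2\phi_i\gamma$. Since $s_i\le6n_i$, these numbers have bounded absolute height. If $x_i$ has degree $m$, then at least $\beta m$ of its conjugates lie within $\varepsilon_i$ of $\tr^2\gamma$, where $\varepsilon_i\to0$. Its Mahler measure is at most $C^m$, with $C$ independent of $i$. If $\beta m\ge2$, the discriminant of its minimal polynomial over $\Z$ satisfies
$$
1\le|\operatorname{disc}|\le\varepsilon_i^{\beta^2m^2/2}\,2^{m^2}C^{2m^2},
$$
which is impossible for large $i$. So the degrees are bounded, and by Northcott's theorem $x_i$ takes finitely many values. Since $\tr\phi_i\gamma\to\tr\gamma$, we have $\tr\phi_i\gamma=\tr\gamma$ for large $i$.

Finitely many traces determine a character \cite[\S1.4]{CS}. Hence, for large $i$, the group $\phi_i(\Lambda)$ is conjugate to $\Lambda$ in $\GL_2(\F)$ and so has finite index in $\Gamma_i$. It follows that $\Lambda$ is nonarithmetic, has algebraic traces, and satisfies $\omega(\Lambda)=0$.

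Now each $\ell_v$ is a constant multiple of $\ell$ on $\Lambda$. Apply Lemma~\ref{lem:rigid} to a constant sequence. It shows that the multiple is zero unless $v$ is induced by the given embedding of the trace field. Thus the traces of $\Lambda$ are algebraic integers and lie in $[-2,2]$ at every other archimedean place. The criteria of Takeuchi \cite{Takeuchi} and Maclachlan--Reid \cite[Theorem 8.3.2]{MR} make $\Lambda$ arithmetic, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The implication $(1)\Rightarrow(2)$ is classical, and we recall the reason. An arithmetic lattice is a finite union of cosets $\gamma\Gamma_0$, where $\Gamma_0$ lies in the norm-one group of an order $\OO$. Each $\gamma$ is a scalar multiple of some $b\in\OO$; see \cite[\S3.2]{Bogachev}. The numbers in $\tr(b\Gamma_0)$ are algebraic integers that are bounded at all archimedean places but the given one. Taking norms of differences shows that they are uniformly separated. So $T(\Gamma)$ is a finite union of uniformly separated sets.

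Condition (2) gives $N_\Gamma(R)=O(R^\nu)$, and hence (3).

For $(3)\Rightarrow(1)$, take $\kappa$ from Proposition~\ref{prop:osc} and then $\delta<1$ from Proposition~\ref{prop:gap}. These propositions show that a nonarithmetic lattice with algebraic traces and covolume at most $V$ violates (3). A lattice with a transcendental trace is Fuchsian and violates (3) by Theorem~\ref{thm:trans}.\qed

\section{Lattices with a transcendental trace}\label{sec:trans}

The upper bound in Theorem~\ref{thm:trans} is \eqref{eq:upper}. For the lower bound we may take $\Gamma<\SL_2(\R)$ reduced, since nontrivial powers of an element with transcendental trace have transcendental trace.

Consider the Zariski closure over $\overline\Q$ of the inclusion in $\operatorname{Hom}(\Gamma,\SL_2(\C))$. It is irreducible, and some trace function is nonconstant on it. Choose in it an irreducible curve through the inclusion on which that function is nonconstant, and let $Y$ be its normalization. We obtain a holomorphic family $(\rho_z)_{z\in Y}$ such that
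\begin{equation}\label{eq:persist}
\tr\gamma=\tr\gamma'\quad\Longrightarrow\quad\tr\rho_z(\gamma)=\tr\rho_z(\gamma')\ \text{ for all }z\in Y.
\end{equation}
Parabolic elements keep their traces $\pm2$ throughout the family.

The set $\mathcal D$ of discrete faithful parameters is nonempty, and it is closed by \cite{Jorgensen}. It is not all of $Y$: a nonconstant trace function omits only finitely many values, so it takes a value $2\cos\theta$ with $\theta/\pi$ irrational. Fix $z_0\in\partial\mathcal D$ and $f\in\Gamma$ with $\rho_{z_0}(f)$ loxodromic. Near $z_0$, conjugate the family holomorphically so that
$$
\rho_z(f)=\diag(\lambda(z)^{-1},\lambda(z)),\qquad|\lambda(z)|>1.
$$
We regard each $\gamma\in\Gamma$ as a matrix of holomorphic functions $\gamma_{jk}(z)$. No element sends one fixed point of $f$ to the other at $z_0$, so $\gamma_{22}(z_0)\ne0$ for all $\gamma$.

The next lemma is a variant of Sullivan's stability argument \cite{Sullivan}.

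\begin{lemma}\label{lem:zero}
Every small open disc $U$ about $z_0$ contains a zero of $m_{22}$ for some $m\in\Gamma$.
\end{lemma}

\begin{proof}
For $\gamma$ not commuting with $f$, put $\xi_\gamma=\gamma_{12}\gamma_{21}$. Then $\xi_\gamma(z_0)\ne0$. Multiplying $\gamma$ on both sides by powers of $f$ leaves $\xi_\gamma$ unchanged, and can achieve $|\gamma_{22}|\asymp1$ and $|\gamma_{12}|\asymp|\gamma_{21}|$ at $z_0$. If $|\xi_\gamma(z_0)|\le1$, the resulting matrix is bounded. By discreteness, $\inf_\gamma|\xi_\gamma(z_0)|>0$.

Suppose that no $\gamma_{22}$ vanishes in $U$. Then no $\gamma_{11}=(\gamma^{-1})_{22}$ vanishes either, so $\xi_\gamma$ omits $-1$. Also
$$
\lambda^{-j}(\gamma f^{-j}\gamma)_{22}=\xi_\gamma+\lambda^{-2j}\gamma_{22}^2\longrightarrow\xi_\gamma,
$$
so $\xi_\gamma$ omits $0$ by Hurwitz's theorem. By Montel's theorem, the $\xi_\gamma$ form a normal family. A second use of Hurwitz's theorem gives $\inf_\gamma|\xi_\gamma(z)|>0$ for every $z\in U$.

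Fix $w$ not commuting with $f$. If $\gamma_n\ne I$ and $\rho_z(\gamma_n)\to I$, then for each $n$ one of $\gamma_n$ and $w\gamma_nw^{-1}$ does not commute with $f$. The corresponding values $\xi(z)$ tend to zero, which is impossible. Hence $U\subset\mathcal D$, contrary to $z_0\in\partial\mathcal D$.
\end{proof}

For $M\in\SL_2(\C)$ with $M_{22}\ne0$, put $x(M)=M_{12}/M_{22}$ and $y(M)=M_{21}/M_{22}$. As a M\"obius transformation,
$$
M(\zeta)=x(M)+\frac{\zeta}{M_{22}^2(1+y(M)\zeta)},
$$
so $x(M)=M(0)$ and $y(M)=M^\tp(0)$. Call $M$ \emph{contracting} if $|x(M)|,|y(M)|<1/4$ and $|M_{22}|>2$. In that case both $M$ and $M^\tp$ map the closed unit disc $\DD$ into its interior with Lipschitz constant less than $1/2$. If $W,W'$ are products of contracting matrices whose last $n\ge1$ factors agree, it follows that
\begin{equation}\label{eq:contract}
|x(W)|,|y(W)|<1,\qquad|W_{22}|^{-2}\le2^{-n},\qquad|y(W)-y(W')|\le2^{1-n}.
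\end{equation}

In the following lemma, $\Gamma_r$ still refers to the original lattice.

\begin{lemma}\label{lem:alphabet}
For all large $r$ there is $\mathcal W\subset\Gamma_r$ with $|\mathcal W|\gg r^2/\log r$ such that, at $z_0$, all $w\in\mathcal W$ are contracting and the discs $w(\DD)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Evaluate all entries at $z_0$. Choose a finite set $F\subset\Gamma$ whose image spans $M_2(\C)$. For each $\gamma$ there are $b,b'\in F$ with $|(b\gamma b')_{22}|\gg\|\rho_{z_0}(\gamma)\|$. For a fixed large $N$, the element $w=f^Nb\gamma b'f^N$ is then contracting. The map $\gamma\mapsto w$ has bounded fibres, so $\Gamma_r$ contains $\gg r^2$ contracting elements. By Lemma~\ref{lem:poly}, there is $\sigma$ such that $\gg r^2/\log r$ of them satisfy $\sigma\le|w_{22}|\le2\sigma$.

If two of these have intersecting discs, then $|x(w)-x(w')|\ll\sigma^{-2}$. The factorization
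$$
w=\begin{pmatrix}1&x(w)\\0&1\end{pmatrix}\begin{pmatrix}w_{22}^{-1}&0\\0&w_{22}\end{pmatrix}\begin{pmatrix}1&0\\y(w)&1\end{pmatrix}
$$
then shows that $w^{-1}w'$ is bounded. Since $\rho_{z_0}$ is discrete and faithful, each disc meets $O(1)$ others. A positive proportion of the discs can therefore be chosen disjoint.
\end{proof}

Given $\varepsilon\in(0,1)$, fix $r>1$ and such a set with $|\mathcal W|\ge r^{2-\varepsilon}$. By continuity there are a disc $U$ about $z_0$ and $\vartheta\in(0,1)$ with the following properties for all $z\in U$. Each $w\in\mathcal W$ is contracting, the discs $w(\DD)$ are at mutual distance at least $\vartheta$, and $|w(\zeta)-w(\zeta')|\ge\vartheta|\zeta-\zeta'|$ on $\DD$.

\begin{lemma}\label{lem:markers}
For every $q$ there are $M_1,\dots,M_q\in\Gamma$ and closed discs $U_1,\dots,U_q\subset U$ such that, for each $i$ and with $M=M_i$:
\begin{enumerate}
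\item $M_j$ is contracting on $U_i$ for all $j\ne i$;
\item $M_{22}$ has a zero inside $U_i$, and $|M_{22}|>2|M_{11}|+|M_{12}|+|M_{21}|$ on $\partial U_i$;
\item $|M_{21}|>2|M_{11}|$ on $U_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:zero}, there are $m\in\Gamma$ and $z_*\in U$ with $m_{22}(z_*)=0$. Then $m_{21}(z_*)\ne0$. At most one of the discs $w(\DD)$ contains $0$, so some $w\in\mathcal W$ has $w_{12}(z_*)\ne0$. We have
$$
(mf^jw)_{22}=\lambda^jm_{22}w_{22}+\lambda^{-j}m_{21}w_{12}.
$$
Since $m_{22}\not\equiv0$, Hurwitz's theorem gives zeros $z_j\to z_*$ of these functions. For large $j$ and any $j'\ne j$, at the point $z_j$ we have
$$
(mf^{j'}w)_{22}=\lambda^{-j'}m_{21}w_{12}\bigl(1-\lambda^{2(j'-j)}\bigr)\ne0.
$$

Taking $q$ large values of $j$ gives elements $m_1,\dots,m_q$ and small closed discs $U_1,\dots,U_q$. On $U_i$, the function $(m_i)_{22}$ vanishes exactly at the centre, while $(m_i)_{21}$ and $(m_j)_{22}$, $j\ne i$, have no zeros. Put $M_i=f^Nm_if^N$. This multiplies the diagonal entries by $\lambda^{-2N}$ and $\lambda^{2N}$ and leaves the others unchanged. All three conditions hold for large $N$.
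\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
Fix an integer $a$ with $2^{-a}<\vartheta$. Then fix $q$, and apply Lemma~\ref{lem:markers}. For a large integer $L$, fix a word $b_0$ of length $aL$ in the alphabet $\mathcal W$. Consider the products
$$
g=b_0M_1b_1M_2b_2\cdots M_qb_q,
$$
where $b_1,\dots,b_q$ run over all words of length $L$. We claim that different choices give different traces.

Suppose that $\tr g=\tr g'$, and let $i$ be the first index with $b_i\ne b_i'$. Cyclic rotation conjugates $g$ and $g'$ to $MW$ and $MW'$, where $M=M_i$. On $U_i$, both $W$ and $W'$ are products of contracting matrices. They begin with $b_i$ and $b_i'$, respectively, and both end with $b_0M_1b_1\cdots M_{i-1}b_{i-1}$. So \eqref{eq:contract} holds with $n=aL$. Write $x,y$ and $x',y'$ for their coordinates. By the choice of $\vartheta$,
\begin{equation}\label{eq:far}
|x-x'|\ge\vartheta^L\quad\text{on }U_i.
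\end{equation}

On the other hand,
\begin{equation}\label{eq:traceformula}
\frac{\tr MW}{W_{22}}=M_{22}+M_{21}x+M_{12}y+M_{11}\bigl(xy+W_{22}^{-2}\bigr).
\end{equation}
By Lemma~\ref{lem:markers}(2) and Rouch\'e's theorem, $\tr MW$ vanishes at some point of $U_i$. By \eqref{eq:persist}, $\tr MW'$ vanishes at the same point. Subtracting the two instances of \eqref{eq:traceformula} there gives
$$
(M_{21}+M_{11}y)(x'-x)=(M_{12}+M_{11}x')(y-y')+M_{11}\bigl(W_{22}^{-2}-(W'_{22})^{-2}\bigr).
$$
By Lemma~\ref{lem:markers}(3) and \eqref{eq:contract}, we get $|x-x'|\le C2^{-aL}$ with $C$ independent of $L$. For large $L$ this contradicts \eqref{eq:far}, proving the claim.

In the original lattice $|\tr g|\le C'r^{(a+q)L}$, with $C'$ independent of $L$. Hence $N_\Gamma(C'r^{(a+q)L})\ge r^{(2-\varepsilon)qL}$ for all large $L$. Since $N_\Gamma$ is monotone,
$$
\liminf_{R\to\infty}\frac{\log N_\Gamma(R)}{\log R}\ge\frac{(2-\varepsilon)q}{a+q}.
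$$
Let $q\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\section{Length gaps and multiplicities}\label{sec:lengths}

\begin{proof}[Proof of Corollary~\ref{cor:moduli}]
Let $S=\Gamma\backslash\HH^2$. A geodesic of length $l$ corresponds to the traces $\pm2\cosh(l/2)$, so
$$
\#(\mathcal L(S)\cap[0,L])=\tfrac12N_\Gamma(2\cosh(L/2))-1.
$$
Theorem~\ref{thm:main} gives (1) with $\beta_g=\frac12+\frac14\delta(4\pi(g-1))$. Finitely many traces determine a surface up to isometry, so only countably many surfaces have all their traces algebraic. Thus (2) follows from Theorem~\ref{thm:trans}. Finally, the separation hypothesis allows at most $1+c^{-1}Le^{\beta L}$ lengths in $[0,L]$, which gives the bounds on $\beta$.
\end{proof}

\begin{remark}
There are $e^{(1-o(1))L}$ closed geodesics of length at most $L$. By Theorem~\ref{thm:trans}, exponential growth of mean multiplicities, as studied in \cite{BCDPm}, therefore forces all traces to be algebraic. The examples below show that it does not force them to be integral.
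\end{remark}

\section{Nonarithmetic examples with almost linear trace growth}\label{sec:example}

We twist an arithmetic surface by a fixed rational element along a geodesic with a very wide collar. Cutting and regluing arithmetic manifolds is a familiar source of nonarithmetic ones; compare \cite{Agol}. Here the collar keeps the denominators small.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $B$ be a quaternion division algebra over $\Q$ that splits over $\R$, and let $\OO\subset B$ be an order. Write $\Lambda(n)$ for the group of norm-one elements of $\OO$ congruent to $1$ modulo $n\OO$. Then $\Lambda=\Lambda(3)$ is a torsion-free cocompact lattice. Let $h\in\Lambda$ be a primitive element whose axis $\alpha$ projects to a simple closed geodesic. The lines $\Lambda\alpha$ cut $\HH^2$ into regions with nonabelian stabilizers. Let $P$ and $P'$ be the two regions adjacent to $\alpha$.

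Choose a prime $p>3$ that splits in the quadratic field $\Q[h]$. Choose $a,a'\in\Lambda(3p)$ which stabilize $P$ and $P'$, respectively, and do not commute with $h$. Diagonalize $h$ over $\Q_p$. An element $z\in\Q[h]$ of norm one becomes $\diag(\zeta,\zeta^{-1})$, and
$$
\tr(aza'z^{-1})=a_{11}a'_{11}+a_{22}a'_{22}+\zeta^2a_{21}a'_{12}+\zeta^{-2}a_{12}a'_{21}.
$$
The off-diagonal entries are nonzero, because $h$ together with either $a$ or $a'$ generates $B$. Since $p$ splits, $|\zeta|_p$ can be made arbitrarily large. Fix $z$ with
\begin{equation}\label{eq:nonint}
\tr(aza'z^{-1})\notin\Z_p,
\end{equation}
and fix an integer $q\ge2$ with $qz^{\pm1}\in\OO$.

Put $\Lambda_j=\langle h\rangle\Lambda(3^j)$. An element of $\bigcap_j\Lambda_j$ commutes with $h$ modulo every power of $3$, so the intersection is $\langle h\rangle$. For any $w$, only finitely many double cosets $\langle h\rangle\gamma\langle h\rangle$ in $\Lambda$ satisfy $d(\alpha,\gamma\alpha)\le w$. Take $w=2\varepsilon^{-1}\log q$. We can then fix $j$ such that distinct lines of $\Lambda_j\alpha$ are more than $w$ apart.

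The element $z$ acts as a translation along $\alpha$. Cut $\Lambda_j\backslash\HH^2$ along the image of $\alpha$ and reglue with this twist. The result is a closed hyperbolic surface. With a base point $o\in P$, its holonomy is
$$
\rho(\gamma)=z_1\cdots z_m\gamma\qquad(\gamma\in\Lambda_j).
$$
Here $m$ is the number of lines of $\Lambda_j\alpha$ separating $o$ from $\gamma o$, and $z_i$ is a $\Lambda_j$-conjugate of $z^{\pm1}$ translating along the $i$th line. Thus $\tr\rho(\gamma)\in q^{-m}\Z$. For the appropriate direction of the twist, $\rho$ is the identity on the stabilizer of $P$ in $\Lambda_j$ and is conjugation by $z$ on that of $P'$. Let $\Gamma$ be the image of $\rho$ in $\PSL_2(\R)$.

Twisting moves the regions between the lines by isometries, so consecutive lines stay more than $w$ apart. The segment from $o$ to $\rho(\gamma)o$ crosses $m$ of the new lines, whence $m\le1+d(o,\rho(\gamma)o)/w$. Up to sign, every trace of size at most $R$ comes from an element with $d(o,\rho(\gamma)o)\le2\log R+O(1)$. All these traces lie in $q^{-n}\Z$ for one integer $n=2w^{-1}\log R+O(1)$. Therefore
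$$
N_\Gamma(R)\ll Rq^n\ll R^{1+\varepsilon}.
$$

It remains to show that $\Gamma$ is nonarithmetic. Let $N$ run through powers of $3$ that tend to infinity in $\R$ and to $1$ in $\Z_p$. For large $N$, both $a^N$ and $(a')^N$ lie in $\Lambda(3^j)$. Since $a,a'\in\Lambda(p)$, these powers converge $p$-adically to $a$ and $a'$. By \eqref{eq:nonint}, the rational number
$$
\tr\rho\bigl(a^N(a')^N\bigr)=\tr\bigl(a^Nz(a')^Nz^{-1}\bigr)
$$
is eventually not an integer. All traces of an arithmetic lattice are algebraic integers, so $\Gamma$ is nonarithmetic.
\end{proof}

\end{document}
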